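\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{On small balls of Gaussian norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60G15, 52A23, 46B09}
\keywords{Gaussian fields, small ball probabilities, lower deviations}

\begin{abstract}
Every norm on $\R^n$ has a linear position in which the norm of a standard Gaussian vector falls below $\delta$ times its mean with probability at most $\exp(-n^{1-\delta^2-o(1)})$, for each fixed $0<\delta<1$. The cube attains this exponent. For general norms, the previous bound had an exponent below $1/4$.
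\end{abstract}

\maketitle

\section{Introduction}

This note concerns the lower tail of $\|G\|$, where $G$ is a standard Gaussian vector in $\R^n$ and $\|\cdot\|$ is an arbitrary norm. If $K$ is the unit ball and $K^\circ$ its polar, then $\|G\|$ is the maximum of the Gaussian field $\{\langle v,G\rangle: v\in K^\circ\}$. Put $M=\E\|G\|$, and for $x\in\R^n$ and positive definite $\Sigma$ let
\begin{equation}
u(x,\Sigma)=\E\|x+\Sigma^{1/2}G\|\,,\qquad D(x,\Sigma)=\nabla_x^2u(x,\Sigma)\,.
\end{equation}
The function $u$ is smooth, it is convex in $x$, and it solves the heat equation
\begin{equation}\label{eq-heat}
\frac{d}{ds}u(x,\Sigma+sA)\Big|_{s=0}=\frac12\tr\big(A\,D(x,\Sigma)\big)\quad\mbox{for symmetric }A\,.
\end{equation}
Integration by parts gives $D(0,I)=\E[v^*G^{\mathsf T}]$, where $v^*$ is the almost surely unique maximizer of the field. Thus $D(0,I)$ is a positive semidefinite matrix of trace $M$, which records how the expected maximum is shared among the directions of $\R^n$.

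\begin{definition}
For a real number $m\ge1$, a norm is $m$-balanced if $D(0,I)\preceq (M/m)I$.
\end{definition}

Every norm on $\R^n$ becomes $n$-balanced after a linear change of variables. Indeed, let $A$ minimize $\E\|AG\|$ subject to $\det A=1$, and differentiate along $Ae^{sZ}$ with $\tr Z=0$. This shows that for the norm $\|A\cdot\|$ the matrix $D(0,I)$ is a multiple of $I$. This is the classical position of minimal mean width for $K^\circ$, see \cite{GM00}. A norm that is invariant under an irreducible group of orthogonal maps, such as that of $\ell_\infty^n$, is $n$-balanced as it stands.

Our main result says that no balanced norm has a heavier lower tail than the cube.

\begin{theorem}\label{thm-sharp}
For any $0<\delta<1$ and $\epsilon>0$ there is $m_0=m_0(\delta,\epsilon)$ such that every $m$-balanced norm with $m\ge m_0$, in any dimension, satisfies
\begin{equation}\label{eq-sharp}
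\P(\|G\|\le\delta M)\le\exp\big(-m^{1-\delta^2-\epsilon}\big)\,.
\end{equation}
In particular, for every norm on $\R^n$ there is an invertible matrix $A$, depending only on the norm, such that
\[
\P\big(\|AG\|\le\delta\,\E\|AG\|\big)\le\exp\big(-n^{1-\delta^2-\epsilon}\big)\quad\mbox{whenever }n\ge m_0(\delta,\epsilon)\,.
\]
\end{theorem}

For $\ell_\infty^n$ we have $m=n$ and $M\sim\sqrt{2\log n}$, so the probability in \eqref{eq-sharp} equals
\[
(1-n^{-\delta^2+o(1)})^n=\exp(-n^{1-\delta^2+o(1)})\,.
\]
The exponent in \eqref{eq-sharp} is therefore the best possible for every $\delta$.

\begin{remark}
Small ball exponents control the diameter of random sections of $K$, as shown by Klartag and Vershynin \cite{KV07}. General estimates in terms of the Lipschitz constant \cite{LO05} or the variance \cite{PV18} of $\|G\|$ give only a power of $\log n$ for the cube. The closest earlier work is that of Paouris, Tikhomirov and Valettas \cite{PTV22}, who obtained powers of $n$ by combining Gaussian smoothing with hypercontractivity. Given $\epsilon>0$, they showed that for small enough $\delta$ every norm has a position with
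\[
\P(\|G\|\le\delta M)\le\exp(-cn^{1/4-\epsilon})\,,
\]
and that $1/4$ can be replaced by $1$ for \emph{unconditional} norms. See also the recent account in \cite[Section 1.6]{Mou26}. To our knowledge it has remained open whether the exponent $1-\epsilon$ can be reached for all norms. Theorem~\ref{thm-sharp} shows that it can, and identifies the exact dependence on $\delta$.
\end{remark}

When $\delta$ is allowed to tend to zero with $m$, we have the following non-asymptotic bound. Throughout, $c_0=1/3200$.

\begin{theorem}\label{thm-explicit}
For every $m\ge1$, every $m$-balanced norm and all $0<\delta\le1/2$,
\begin{equation}\label{eq-explicit}
\P(\|G\|\le\delta M)\le\exp\big(-c_0\,m^{1-128\delta^2}\big)\,.
\end{equation}
\end{theorem}

Since the dimension does not appear in \eqref{eq-explicit}, the bound has consequences for Gaussian processes. Let $X$ be a centered Gaussian vector in a separable Banach space. Its error of approximation by rank $m$ is
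\[
l_m(X)=\inf\E\Big\|\sum_{i>m}\xi_ix_i\Big\|\,,
\]
where the infimum is over all convergent series $\sum_{i\ge1}\xi_ix_i$ having the law of $X$, with $\xi_i$ independent standard Gaussian variables.

\begin{coro}\label{cor-rank}
Suppose that $\P(\|X\|\le r)\ge e^{-h}$ for some $r>0$ and $h\ge1$. Then for every integer $m\ge h/c_0^2$,
\begin{equation}\label{eq-rank}
l_m(X)\le16\,r\sqrt{\frac{\log m}{\log(m/h)}}\,.
\end{equation}
\end{coro}

\begin{proof}
Expand $X$ in an orthonormal basis of its Cameron--Martin space. The partial sums converge in $L^1$, and they satisfy the hypothesis by Anderson's inequality \cite{And55}. We may thus assume that $X=G$ and that $\|\cdot\|$ is a norm on $\R^n$, with $n>m$ since otherwise $l_m=0$. Consider
\[
\Psi(\Sigma)=\log u(0,\Sigma)-\frac1{2m}\log\det\Sigma\,,\qquad 0\prec\Sigma\preceq I\,.
\]
If $\sigma_1\ge\dots\ge\sigma_n$ are the eigenvalues of $\Sigma$, then $u(0,\Sigma)$ is at least a constant multiple of $\sqrt{\sigma_1}$. Hence $\Psi(\Sigma)\ge\mathrm{const}+\frac1{2m}\log(1/\sigma_n)$, and $\Psi$ has a minimizer $\Sigma$. Set
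\[
M'=u(0,\Sigma)\,,\qquad Y=\Sigma^{-1}/m-D(0,\Sigma)/M'\,.
\]
By \eqref{eq-heat}, the derivative of $\Psi$ in direction $A$ is $-\frac12\tr(AY)$. The admissible directions $A=-ww^{\mathsf T}$ give $Y\succeq0$. The direction $A=I-\Sigma$ then shows that $Y$ vanishes on the range $F$ of $I-\Sigma$.

For the norm $\|\Sigma^{1/2}\cdot\|$, the role of $D(0,I)$ is played by
\[
\Sigma^{1/2}D(0,\Sigma)\Sigma^{1/2}=M'\big(I/m-\Sigma^{1/2}Y\Sigma^{1/2}\big)\,.
\]
So this norm is $m$-balanced. The displayed matrix is positive semidefinite, has trace $M'$ and equals $M'/m$ on $F$, whence $\dim F\le m$. As $\Sigma$ is the identity on $F^\perp$, Jensen's inequality gives $l_m(G)\le\E\|P_{F^\perp}G\|\le M'$, where $P_{F^\perp}$ is the orthogonal projection.

Let $\delta=r/M'$. If $\delta>1/2$, then \eqref{eq-rank} follows at once. Otherwise, Anderson's inequality and Theorem~\ref{thm-explicit} give
\[
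e^{-h}\le\P(\|\Sigma^{1/2}G\|\le r)\le\exp(-c_0m^{1-128\delta^2})\,.
\]
Hence $128\delta^2\log m\ge\log(c_0m/h)\ge\frac12\log(m/h)$, which yields \eqref{eq-rank}.
\end{proof}

\begin{remark}
If $-\log\P(\|X\|\le r)=O(r^{-\alpha})$ as $r\to0$, Corollary~\ref{cor-rank} gives $l_m(X)=O(m^{-1/\alpha}\sqrt{\log m})$ in every separable Banach space. The general bound of Li and Linde \cite{LL99} has $\log m$ in place of $\sqrt{\log m}$. The square root cannot be improved: for Brownian motion in the uniform norm, $\alpha=2$ and $l_m$ is of order $\sqrt{(\log m)/m}$, see \cite{MW96}.
\end{remark}

The same construction bounds the volume of $K$. Here and below, $C$ denotes absolute constants.

\begin{prop}\label{prop-volume}
Every $n$-balanced norm on $\R^n$ satisfies $M\vol(K)^{1/n}\le C\sqrt{\log(3n)}$.
\end{prop}

This is a dual form of the reverse Urysohn inequality, with the order attained by the cube. The classical bound, which uses $K$-convexity, has $\log n$ instead (see \cite{Pis89}). We understand that the sharp order has recently been obtained by other means, in work of Paouris and Pathak and of Bizeul that follows the solution of the slicing problem. We claim no priority for Proposition~\ref{prop-volume}, and include it because its proof here is short.

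\begin{remark}
Our starting point is an idea of Chatterjee, Dembo and Ding \cite{CDD13}. They split a Gaussian field as $\sqrt t\,\bar\eta+\sqrt{1-t}\,\tilde\eta$, with independent copies $\bar\eta$ and $\tilde\eta$, and find that the maximum comes from the level set of $\bar\eta$ at height about $\sqrt t\,M$. If we average the maximizer over $\tilde\eta$, we get a point $b\in K^\circ$ whose mean height in $\bar\eta$ is $\sqrt t\,M$. When the level set is widely spread, $b$ is a short vector, and lowering the field at a short vector requires a large shift of the noise. To keep $b$ short, we perform the splitting gradually, and slow it down in the directions in which $b$ would move too fast.

Several other ingredients are borrowed. Splitting at an adapted matrix speed is a form of Eldan's stochastic localization \cite{Eld13}, which was applied to norms in \cite{EL14} and used with a capped covariance in \cite{EMZ20}. Lemma~\ref{lem-fisher} is a matrix form of the reverse logarithmic Sobolev inequality \cite{BL06} and rests on a convexity theorem of Lieb \cite{Lie73}, compare \cite{CT14}. Permuting the indices of a third-order tensor is a device familiar from \cite{Che21,Gua24}. Finally, $D(0,I)$ is an analog of the convex influences of \cite{DNS22}.
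\end{remark}

Three questions are not answered by our proofs.

\medskip\noindent
$\bullet$ Can the factor $m^{-\epsilon}$ in \eqref{eq-sharp} be replaced by a negative power of $\log m$?

\medskip\noindent
$\bullet$ Does every $m$-balanced norm satisfy $\var\|G\|\le CM^2/\log^2(3m)$, as the cube does?

\medskip\noindent
$\bullet$ Which balanced norms attain the exponent $1-\delta^2$?

\section{Proofs}

We first set up the construction that is common to all the proofs. Fix an $m$-balanced norm and scale it so that $M=m$. Then $D(0,I)\preceq I$ and $\tr D(0,I)=m$. We write $|\cdot|$ for the Euclidean norm, and apply scalar functions to symmetric matrices through their eigenvalues.

The gradient $\nabla_xu$ is an average of points of $K^\circ$, so it lies in $K^\circ$. Each $v\in K^\circ$ satisfies $\sqrt{2/\pi}\,|v|=\E|\langle v,G\rangle|\le m$. For a unit vector $e$, integration by parts gives
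\[
\langle e,D(x,\Sigma)e\rangle=\E\big[\langle v^*,e\rangle\langle\Sigma^{-1/2}e,G\rangle\big]\,,
\]
where $v^*\in K^\circ$ is the maximizer for $x+\Sigma^{1/2}G$. Consequently, for $a>0$,
\begin{equation}\label{eq-hessian}
0\preceq D(x,\Sigma)\preceq ma^{-1/2}I\qquad\mbox{whenever }\Sigma\succeq aI\,.
\end{equation}
Likewise, all $x$-derivatives of $u$ of positive order are bounded on $\{\Sigma\succeq aI\}$. By \eqref{eq-heat}, $D$ is Lipschitz on this set.

Fix $0<T<1$ and a continuous non-decreasing function $\lambda:[0,T]\to[1,\infty)$, which we call the \emph{cap}. Let $\theta_t(y)=\lambda_t/\max(y,\lambda_t)$. Given a standard Brownian motion $B$ in $\R^n$, solve
\begin{equation}\label{eq-sde}
dX_t=\theta_t(D_t)\,dB_t\,,\qquad d\Sigma_t=-\theta_t(D_t)^2\,dt\,,\qquad D_t=D(X_t,\Sigma_t)\,,
\end{equation}
with $X_0=0$ and $\Sigma_0=I$. A Lipschitz scalar function acts on symmetric matrices as a Lipschitz map for the Hilbert--Schmidt norm. Also, $0\le\theta_t\le1$ forces $\Sigma_t\succeq(1-t)I$. Hence \eqref{eq-sde} has a unique strong solution on $[0,T]$. Here $X_t$ is the part of the Gaussian vector revealed so far, and $\Sigma_t$ is the covariance of the rest. Without the cap we would have $X_t=B_t$ and $\Sigma_t=(1-t)I$, which is the splitting of \cite{CDD13}.

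Let $b_t=\nabla_xu(X_t,\Sigma_t)\in K^\circ$. By \eqref{eq-heat} and It\^o's formula, $b_t$ and $D_t$ are bounded martingales. Since $b_0=0$ by symmetry, we have
\begin{equation}\label{eq-martingale}
b_t=\int_0^t\min(D_s,\lambda_s)\,dB_s\,,\qquad \E\tr D_t=m\,.
\end{equation}
The fraction of the trace that is lost to the cap is
\[
q=\frac1{mT}\int_0^T\E\tr(D_t-\lambda_t)_+\,dt\,.
\]
From \eqref{eq-martingale} we get $\E\langle b_T,B_T\rangle=mT(1-q)$ and $\E|b_T|^2\le\lambda_TmT$.

Now take $G=B_T/\sqrt T$ and write $\P(\|G\|\le\delta m)=e^{-h}$. Talagrand's inequality \cite{Tal96} states that the squared quadratic transportation distance between a law $\nu$ and the standard Gaussian law is at most twice the relative entropy of $\nu$. Applied to the Gaussian law conditioned on $\delta mK$, it gives $\E\operatorname{dist}(G,\delta mK)^2\le2h$, where the distance is Euclidean. As $b_T\in K^\circ$,
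\[
\langle b_T,G\rangle\le\delta m+|b_T|\operatorname{dist}(G,\delta mK)\,.
\]
Taking expectations, we find that $m\sqrt T(1-q)\le\delta m+\sqrt{2h\lambda_TmT}$. That is,
\begin{equation}\label{eq-reduction}
-\log\P(\|G\|\le\delta M)\ge\frac m{2\lambda_T}\Big(1-q-\frac\delta{\sqrt T}\Big)_+^2\,.
\end{equation}

It remains to find a low cap for which $q$ is small. For $\tau>0$ and $y,z\ge0$, let
\begin{gather*}
\phi_\tau(y)=(y+\tau)\log(1+y/\tau)-y\,,\qquad \rho_\tau(y)=y-\tau\log(1+y/\tau)\,,\\
\kappa_\tau(y,z)=\int_0^1\frac{d\alpha}{\tau+\alpha y+(1-\alpha)z}\,.
\end{gather*}
Then $\phi_\tau$ is convex, $\rho_\tau=-\tau\partial_\tau\phi_\tau\ge0$, and $\kappa_\tau(y,z)$ is the divided difference of $\phi_\tau'$. Moreover,
\begin{equation}\label{eq-phi}
0\le\phi_\tau(y)\le y\log(1+y/\tau)\,,\qquad \kappa_\tau(y,0)=y^{-1}\log(1+y/\tau)\,.
\end{equation}
If $A\succeq0$ is diagonal with entries $a_i$ and $Z$ is symmetric, the standard formula for the second derivative of a trace function reads
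\begin{equation}\label{eq-Q}
Q_\tau(A,Z):=\frac{d^2}{ds^2}\tr\phi_\tau(A+sZ)\Big|_{s=0}=\sum_{i,j}Z_{ij}^2\,\kappa_\tau(a_i,a_j)\,.
\end{equation}

At a point $(x,\Sigma)$, let $d_1,\dots,d_n$ be the eigenvalues of $D(x,\Sigma)$. Let $H_{ijk}=\partial_i\partial_j\partial_ku(x,\Sigma)$, computed in a corresponding orthonormal eigenbasis. For a smooth positive function $\tau_t$, It\^o's formula gives
\begin{equation}\label{eq-ito}
\E\tr\phi_{\tau_t}(D_t)+\int_0^t\frac{\dot\tau_s}{\tau_s}\,\E\tr\rho_{\tau_s}(D_s)\,ds=\tr\phi_{\tau_0}(D_0)+\int_0^t\E\,\mathcal S_s\,ds\,,
\end{equation}
where, with $d_i$ and $H$ evaluated at $(X_t,\Sigma_t)$,
\begin{equation}\label{eq-S}
\mathcal S_t=\frac12\sum_{i,j,k}\theta_t(d_k)^2\,H_{ijk}^2\,\kappa_{\tau_t}(d_i,d_j)\,.
\end{equation}
Our only estimate on $H$ is Lemma~\ref{lem-fisher}, proved at the end. It says that if $\Sigma\succeq(s+a)I$ with $s,a>0$, then for all $\tau>0$ and $J\subseteq\{1,\dots,n\}$,
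\begin{equation}\label{eq-fisher}
\frac12\sum_{i,j\in J}\sum_{k=1}^nH_{ijk}^2\,\kappa_\tau(d_i,d_j)\le\frac1s\log\Big(1+\frac m{\tau\sqrt a}\Big)\sum_{i\in J}d_i\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-sharp}]
Fix $\mu>0$ with $2\mu<\min(\epsilon,1-\delta^2)$, and take
\[
T=\delta^2+\mu\,,\qquad \lambda_t=m^{t+\mu}\,,\qquad L=\log m\,.
\]
Asymptotic notation refers to $m\to\infty$. It is uniform in the norm, the dimension, the time $t\le T$ and the state of the process. We shall prove that $q=o(1)$. Then \eqref{eq-reduction} bounds $-\log\P(\|G\|\le\delta M)$ from below by
\[
\tfrac12\,m^{1-\delta^2-2\mu}\big(1-\delta/\sqrt T-o(1)\big)^2\,,
\]
which exceeds $m^{1-\delta^2-\epsilon}$ for large $m$.

Since $\Sigma_t\succeq(1-t)I$, we may apply \eqref{eq-fisher} at time $t$ with $a=(1-t)/L$ and $s=1-t-a$. If $\tau=\lambda_tm^{o(1)}$, the factor on its right side is $(1-t-\mu+o(1))L/(1-t)$. For any such $\tau$ and any $J$, we thus have
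\begin{equation}\label{eq-fisher2}
\frac12\sum_{i,j\in J}\sum_kH_{ijk}^2\,\kappa_\tau(d_i,d_j)\le(1-\mu+o(1))\,L\sum_{i\in J}d_i\,.
\end{equation}
The logarithm of the cap grows at rate $L$, slightly faster than the rate in \eqref{eq-fisher2}. To exploit this margin, define
\[
p(w)=\frac1{mT}\int_0^T\E\tr\big(D_t\,\mathbf 1\{D_t\ge e^{-w}\lambda_t\}\big)\,dt\,,\qquad w\ge0\,.
\]
Clearly $q\le p(w)\le1$. With $w_r=(\log L)^r$, we claim that for each fixed integer $r\ge1$,
\begin{equation}\label{eq-claim}
p(w_r)\le(1-\mu)\,p(w_{r+1})+o(1)\,.
\end{equation}
Iterating \eqref{eq-claim} gives $q\le(1-\mu)^N+o(1)$ for every fixed $N$, and so $q=o(1)$.

To prove \eqref{eq-claim}, introduce three levels depending on $t$,
\[
\tau'=e^{-w_{r+1}}\lambda_t\,,\qquad \tau=e^{-2w_r}\lambda_t\,,\qquad \Lambda=L\lambda_t\,.
\]
All three are of the form $\lambda_tm^{o(1)}$. For large $m$ they satisfy $1\le2\tau'\le\tau\le\lambda_t\le\Lambda$, and $\log(1+\Lambda/\tau)=O(w_r)$. Use \eqref{eq-ito} with $\tau_t=\tau$, so that $\dot\tau_t/\tau_t=L$. By \eqref{eq-phi} and $D_0\preceq I$ we have $\tr\phi_{\tau_0}(D_0)\le m$. Also, $\rho_\tau(y)\ge(1-o(1))y$ for $y\ge e^{-w_r}\lambda_t=e^{w_r}\tau$. Therefore,
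\begin{equation}\label{eq-balance}
(1-o(1))\,LmT\,p(w_r)\le m+\int_0^T\E\,\mathcal S_t\,dt\,.
\end{equation}
We split the sum \eqref{eq-S} into three parts, according to $y=\max(d_i,d_j)$ and $z=\min(d_i,d_j)$.

\smallskip
(a) Pairs with $z\ge\tau'$. Use $\theta_t\le1$ and \eqref{eq-fisher2} with $J=\{i:d_i\ge\tau'\}$. These pairs contribute at most
\[
(1-\mu+o(1))\,L\tr\big(D_t\mathbf 1\{D_t\ge\tau'\}\big)\,.
\]

\smallskip
(b) Pairs with $z<\tau'$ and $y\le\Lambda$. By the definition of $\kappa$, we have $\kappa_\tau(y,z)\le\kappa_\tau(y,0)$ and $\kappa_{\tau'}(y,z)\ge\kappa_{2\tau'}(y,0)$. Hence, by \eqref{eq-phi},
\[
\frac{\kappa_\tau(y,z)}{\kappa_{\tau'}(y,z)}\le\frac{\log(1+y/\tau)}{\log(1+y/(2\tau'))}\le\frac{\log(1+\Lambda/\tau)}{\log(1+\Lambda/(2\tau'))}=O\Big(\frac{w_r}{w_{r+1}}\Big)=o(1)\,.
\]
For the second inequality, put $\beta=2\tau'/\tau\le1$ and $\zeta=\log(1+y/(2\tau'))$. The numerator is then $\log(1-\beta+\beta e^\zeta)$. This is convex in $\zeta$ and vanishes at $\zeta=0$, so its ratio to $\zeta$ is non-decreasing. Now apply \eqref{eq-fisher2} at level $\tau'$, with $J$ the set of all indices. These pairs contribute $o(L)\tr D_t$.

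\smallskip
(c) Pairs with $z<\tau'$ and $y>\Lambda$. At the cost of a factor $2$, we may assume that $d_i=y$ and $d_j=z$. Then
\[
\kappa_\tau(d_i,d_j)\le\kappa_\tau(\Lambda,0)=O(w_r)/\Lambda\,.
\]
Since $d_j\le\lambda_t$, we have $\kappa_{\lambda_t}(d_j,d_k)\ge1/(2\max(d_k,\lambda_t))$, and so
\[
\theta_t(d_k)^2\le\theta_t(d_k)\le2\lambda_t\,\kappa_{\lambda_t}(d_j,d_k)\,.
\]
These pairs therefore contribute at most
\[
\frac{O(w_r)}L\sum_{i,j,k}H_{ijk}^2\,\kappa_{\lambda_t}(d_j,d_k)\,.
\]
Being a third derivative, $H$ is symmetric in its three indices. We may thus apply \eqref{eq-fisher2} to the pair $(j,k)$, and the contribution is $O(w_r)\tr D_t=o(L)\tr D_t$.

\smallskip
Adding the three parts and using $\E\tr D_t=m$, we obtain
\[
\int_0^T\E\,\mathcal S_t\,dt\le LmT\big((1-\mu)\,p(w_{r+1})+o(1)\big)\,.
\]
Together with \eqref{eq-balance}, this proves \eqref{eq-claim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-explicit}]
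Suppose that $T\le1/4$, with any cap. Then $\Sigma_t\succeq\frac34I$. We apply \eqref{eq-fisher} with $s=1/4$, $a=1/2$, $\tau=1$ and all indices, and insert the result in \eqref{eq-ito} with $\tau_t=1$. This gives
\begin{equation}\label{eq-entropy}
\E\tr\phi_1(D_t)\le\tr\phi_1(D_0)+4tm\log(3m)\,,\qquad t\le T\,.
\end{equation}
By \eqref{eq-phi}, $\tr\phi_1(D_0)\le m\log2$.

For $\delta\le1/8$, take $T=16\delta^2$ and the constant cap $\lambda=4e(3m)^{8T}$. If $y\ge\lambda$, then
\[
\phi_1(y)\ge y(\log\lambda-1)=2y\big(\log2+4T\log(3m)\big)\,.
\]
Hence \eqref{eq-entropy} gives $\E\tr(D_t-\lambda)_+\le m/2$, so that $q\le1/2$. Using \eqref{eq-reduction} and $3^{8T}\le9$, we conclude that
\[
-\log\P(\|G\|\le\delta M)\ge\frac m{32\lambda}\ge\frac{m^{1-128\delta^2}}{1152\,e}\ge c_0\,m^{1-128\delta^2}\,.
\]

For $1/8<\delta\le1/2$, the right side of \eqref{eq-explicit} is at least $e^{-c_0}$. The Gaussian Poincar\'e inequality gives $\var\|G\|\le\max_{v\in K^\circ}|v|^2\le\frac\pi2M^2$. By the Paley--Zygmund inequality,
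\[
\P(\|G\|\le M/2)\le1-(4+2\pi)^{-1}\le e^{-c_0}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-volume}]
Here $m=n$ and $D_0=I$. Take $T\le1/4$ and the cap $\lambda=1$. Since $\phi_1$ is convex and $\phi_1''\ge1/2$ on $[0,1]$,
\[
\phi_1(y)-\phi_1(1)-\phi_1'(1)(y-1)\ge\tfrac14(1-y)_+^2\,.
\]
So \eqref{eq-entropy} and $\E\tr D_t=n$ give $\E\tr(I-D_t)_+^2\le16tn\log(3n)$. By \eqref{eq-martingale}, $B_T-b_T=\int_0^T(I-D_t)_+\,dB_t$, and therefore
\[
\E|B_T-b_T|^2\le8T^2n^2r_0^2\,,\qquad\mbox{where } r_0=\sqrt{\log(3n)/n}\,.
\]
Let $K_r=\{x\in K:|x|\le r\}$. For $x\in K_r$ we have $\langle x,B_T\rangle\le1+r|B_T-b_T|$. For $r\ge r_0$ we may choose $T=1/(4nrr_0)$, which yields
\[
\E\max_{x\in K_r}\langle x,G\rangle\le T^{-1/2}+\sqrt{8T}\,nrr_0\le4\sqrt{nrr_0}\,.
\]

Let $\mathcal N(S,r)$ be the largest size of an $r$-separated subset of $S$ in Euclidean distance. Sudakov's inequality states that $r\sqrt{\log\mathcal N(S,r)}\le C\,\E\sup_{x\in S}\langle x,G\rangle$ (see \cite{Pis89}). It gives $\log\mathcal N(2K_r,r)\le Cnr_0/r$ for $r\ge r_0$. A maximal $2r$-separated subset of $K$ provides a cover of $K$ by translates of $2K_r$, so
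\[
\mathcal N(K,r)\le\mathcal N(K,2r)\,\mathcal N(2K_r,r)\,.
\]
Iterating over $r=2^jr_0$, $j\ge0$, we get $\mathcal N(K,r_0)\le e^{Cn}$. Thus $K$ is covered by $e^{Cn}$ Euclidean balls of radius $r_0$, and $\vol(K)^{1/n}\le Cr_0/\sqrt n$. Since $M=n$, this is the assertion.
\end{proof}

\begin{lemma}\label{lem-fisher}
For any norm with $M=m$, the bound \eqref{eq-fisher} holds at every point $(x,\Sigma)$ with $\Sigma\succeq(s+a)I$, for all $s,a,\tau>0$ and $J\subseteq\{1,\dots,n\}$.
\end{lemma}

\begin{proof}
We first check that $Q_\tau(A,Z)$ is jointly convex in $A\succeq0$ and symmetric $Z$. On matrices with the Hilbert--Schmidt inner product, consider the positive definite operator
\[
\mathcal L_{\alpha,A}Y=\tau Y+\alpha AY+(1-\alpha)YA\,.
\]
By \eqref{eq-Q} and the definition of $\kappa_\tau$,
\[
Q_\tau(A,Z)=\int_0^1\langle Z,\mathcal L_{\alpha,A}^{-1}Z\rangle\,d\alpha=\int_0^1\sup_Y\big\{2\langle Z,Y\rangle-\langle Y,\mathcal L_{\alpha,A}Y\rangle\big\}\,d\alpha\,.
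\]
The expression in braces is affine in $(A,Z)$, which proves the convexity.

Fix the eigenbasis of $D(x,\Sigma)$, and let $W$ be a standard Brownian motion in $\R^n$. For $0\le t\le s$, let $A_t$ and $Z^k_t$ be the $J\times J$ blocks of $D$ and $\partial_kD$, both evaluated at $(x+W_t,\Sigma-tI)$. By \eqref{eq-heat} these are bounded martingales, and $dA_t=\sum_kZ^k_t\,dW^k_t$. It\^o's formula and Jensen's inequality give
\[
\E\tr\phi_\tau(A_s)-\tr\phi_\tau(A_0)=\frac12\int_0^s\sum_k\E\,Q_\tau(A_t,Z^k_t)\,dt\ge\frac s2\sum_kQ_\tau(A_0,Z^k_0)\,.
\]
By \eqref{eq-Q}, the last expression is $s$ times the left side of \eqref{eq-fisher}. On the other hand, $\Sigma-sI\succeq aI$, so $A_s\preceq ma^{-1/2}I$ by \eqref{eq-hessian}. Hence, by \eqref{eq-phi}, the first expression is at most
\[
\log\Big(1+\frac m{\tau\sqrt a}\Big)\,\E\tr A_s=\log\Big(1+\frac m{\tau\sqrt a}\Big)\sum_{i\in J}d_i\,.\qedhere
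\]
\end{proof}

\end{document}
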